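\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
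\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\fpt}{fpt}
\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}\ }

\begin{document}
\title{Birational geometry of smooth Fano hypersurfaces of index two in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that over an algebraically closed field of characteristic $p>0$, every smooth hypersurface $X\subset\PP^{n+1}$ of degree $n$ is irrational, provided that $n$ exceeds an absolute constant.

More precisely, we show that every Mori fibre space birational to $X$ is either $X$ itself or is given by a pencil of hyperplane sections. In particular, $X$ is not ruled and its birational automorphisms are regular.

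Pukhlikov obtained this description for a general complex hypersurface. Our result has no genericity assumption and applies over $\overline{\mathbb F}_p$. The main tool is an estimate for Hasse derivatives which takes the place of the Nadel vanishing theorem.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Results on birational geometry}
Fix an algebraically closed field $k$ of characteristic $p>0$ and a smooth hypersurface $X\subset\PP^{n+1}_k$ of degree $n$. Thus $-K_X=2H$, where $H$ is the hyperplane class. The theorems below hold for $n\ge n_0$, where $n_0$ is an absolute constant. In particular, $n_0$ does not depend on $p$.

\begin{introtheorem}[\S\ref{sec:main}]\label{A}
The variety $X$ is not ruled. In particular, it is not rational.
\end{introtheorem}

This is a consequence of a description of all the fibrations on $X$ of the following kind.

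\begin{definition}
A \emph{Fano fibration} is a projective morphism $\phi:V\to S$ of normal varieties such that $\phi_*\cO_V=\cO_S$, $\dim S<\dim V$, and $-K_V$ is $\Q$-Cartier and $\phi$-ample.
\end{definition}

\begin{introtheorem}[\S\ref{sec:main}]\label{B}
Let $V\to S$ be a Fano fibration and let $\chi:X\dashrightarrow V$ be a birational map.
\begin{enumerate}
\item If $\dim S>0$, then $\chi^*k(S)=k(\ell_1/\ell_2)$ for some linear forms $\ell_1,\ell_2$.
\item If $S$ is a point and $V$ is terminal and $\Q$-factorial of Picard rank one, then $\chi$ is an isomorphism. In particular, $\operatorname{Bir}(X)=\operatorname{Aut}(X)$.
\end{enumerate}
\end{introtheorem}

\subsection{Results on singularities of pencils}
By a \emph{pencil of degree $m$} we mean an ideal sheaf $\fa=(g_1,g_2)$ on $X$, generated by two forms of degree $m\geq 1$ whose divisors have no common component. We denote by $A(v)$ the log discrepancy of a divisorial valuation $v$ over $X$. The following bound on log canonical thresholds is a main step towards Theorem \ref{B}.

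\begin{introtheorem}[\S\ref{sec:C}]\label{C}
There is an absolute constant $c_1>2$ with the following property. Let $\fa$ be a pencil of degree $m$ such that $\mult_B\fa\le 3m/4$ for every linear section $B\subset X$ of codimension two. Then $c_1v(\fa)\le mA(v)$ for every divisorial valuation $v$.
\end{introtheorem}

\begin{remark}
One step of the proof is a compactness argument for convex sets, and we have not computed $n_0$ or $c_1$.
\end{remark}

\subsection{Background and motivation}
\subsubsection{The Noether--Fano method}
Smooth complex Fano hypersurfaces of index one and dimension at least $3$ are birationally superrigid. This was proved in a series of works, from \cite{IM} to \cite{dF13}; see the survey \cite{Kol19}. A hypersurface of index two is never rigid, since every pencil of hyperplane sections defines a Fano fibration. Pukhlikov \cite{Puk16} proved that a Zariski general complex hypersurface of index two and dimension at least $16$ has no other rationally connected fibrations, and that its birational automorphisms are regular. For what is expected of arbitrary smooth hypersurfaces, see the introduction of \cite{Puk16} and \cite[\S8]{dF14}.

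\subsubsection{Positive characteristic}
A birational map in characteristic $p$ need not lift, so the complex results say nothing about $X$. Their proofs do not carry over either, for the following reasons.
\begin{enumerate}
\item They use resolution of singularities.
\item Maximal singularities with small centres are excluded by consequences of Kodaira vanishing: the connectedness principle in \cite{Puk16}, and Nadel vanishing in \cite{dF13,Zhu}.
\item Nadel vanishing is false for test ideals, even on $\PP^N$. Let $D$ be the cone $x_1^{p+1}+\dots+x_N^{p+1}=0$, with $N>p$. The test ideal $\tau$ of $\frac23D$ defines a non-empty finite scheme. Hence $H^1(\tau(-1))\ne0$, although $-H-K_{\PP^N}-\frac23D$ is ample.
\end{enumerate}

\subsection{Further related results}
Degeneration methods \cite{Kol95,Sch} prove irrationality in much smaller degrees. Over an uncountable algebraically closed field of characteristic $\ne2$, a very general hypersurface of degree at least $4$ is now known to be stably irrational \cite{Hot,BBPZ}. These results do not apply to a prescribed hypersurface, or over $\overline{\mathbb F}_p$. Cubic threefolds can be treated using Prym varieties \cite{Mur}. We know of no earlier example of an irrational smooth Fano hypersurface over $\overline{\mathbb F}_p$ of index at least $2$ and dimension at least $4$.

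\subsection{Ideas of the proofs}
\subsubsection{A substitute for Nadel vanishing}
Suppose that a form $f$ is mildly singular outside a set $\Sigma$ of small dimension. We want to bound $v(f)$ for valuations centred in $\Sigma$. Zhuang \cite{Zhu} does this in characteristic zero by comparing two bounds for the colength of a multiplier ideal: a global one, which comes from Nadel vanishing, and a local one, which is exponential in $n$.

We make a comparison of the same type for the ideal generated by the Hasse derivatives of $f$ along three-dimensional linear sections. The global bound uses only Serre vanishing, and is much weaker than Nadel's. To compensate, we show that differentiating in three directions costs only a \emph{relative} log discrepancy. The local bound then exceeds the global one by a factor exponential in $n$. See Theorem \ref{thm:ext}.

\subsubsection{Proof of Theorem \ref{C}}
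By the above, it is enough to work outside a set of dimension $3$. There, Pukhlikov's multiplicity bound shows that the $F$-pure threshold of $\fa$ is at least $2/m$. We need a constant larger than $2$, and for $F$-pure thresholds this can fail. We show that when it fails, either $\fa$ has high multiplicity along a linear section, or derivatives of small order raise the threshold almost to $3/m$.

\subsubsection{Proof of Theorems \ref{A} and \ref{B}}
A Fano fibration gives a pencil with a non-canonical singularity. By Theorem \ref{C}, such a pencil has multiplicity more than $m/2$ along a linear section. We blow up this section and select a fibre by the method of supermaximal singularities \cite{Puk98}. A second application of Theorem \ref{thm:ext}, along this fibre, shows that the pencil is composed of hyperplane sections.

\subsection{Structure of the paper}
Conventions are collected in \S\ref{sec:prel}. In \S\ref{sec:res} we bound multiplicities along large subvarieties, and in \S\ref{sec:local} we prove the local estimates. In \S\ref{sec:der} and \S\ref{sec:ext} we develop the substitute for Nadel vanishing. Theorem \ref{C} is proved in \S\ref{sec:C}. In \S\ref{sec:fib} we study the blow-up of a linear section, and in \S\ref{sec:main} we prove Theorems \ref{A} and \ref{B}.

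\section{Notations and preliminaries}\label{sec:prel}
\subsection{Conventions}
\begin{enumerate}
\item The letter $q$ denotes a power of $p$. We enlarge $n_0$ finitely many times without comment.
\item A divisorial valuation is $v=\ord_E$, where $E$ is a prime divisor on a normal birational model. For a rational top differential form $\omega$ we put $v(\omega)=1+\ord_E\omega$, and we extend this to positive multiples of $v$ by scaling. The restriction of $v$ to a subfield containing $k$ is trivial or is a positive integer multiple of a divisorial valuation.
\item We have $A(v)=v(\omega)$, where $\omega$ generates the canonical sheaf at the centre of $v$. On a smooth variety, $A(v)$ is at least the codimension of the centre. For a form $g$ we put $v(g)=v(g/\ell^{\deg g})$, where $\ell$ is a linear form not vanishing at the centre.
\item For a pencil $\fa=(g_1,g_2)$ we put $Z_\fa=\dv g_1\cdot\dv g_2$. The number $\mult_yZ_\fa$ is the colength at $y$ of the restriction of $\fa$ to a general two-dimensional linear section through $y$.
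\item Let $y$ be a smooth point, $P$ a tangent direction at $y$, and $0<\eps\le1$. Choose local coordinates such that $P$ is tangent to the last axis. We denote by $v^P_\eps$ the monomial valuation with weights $(1+\eps,\dots,1+\eps,1)$. It does not depend on the coordinates, and $v^P_\eps(g)$ is upper semi-continuous in $(y,P)$.
\item For an ideal $I$ of $k[[x_1,\dots,x_N]]$, the $F$-pure threshold \cite{TW} is
$$\fpt(I)=\lim_{q\to\infty}\tfrac1q\sup\{r: I^r\not\subset\fm^{[q]}\},\qquad \fm^{[q]}=(x_1^q,\dots,x_N^q).$$
It is monotone in $I$, depends only on the integral closure of $I$, and does not increase under restriction to a smooth subscheme. Also, $\fpt(\fm^\nu)=N/\nu$.
\end{enumerate}

\subsection{Two standard facts}
The Gauss map of $X$ is finite, since it is given by forms of degree $n-1$ with no common zero on $X$. Hence a linear section of codimension $j$ has singular locus of dimension at most $j-1$. For $j\le2$ such a section is therefore integral. Its homogeneous coordinate ring is factorial, being a complete intersection that is regular in codimension $3$ \cite[XI, 3.14]{SGA}.

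\begin{lemma}\label{lem:can}
Suppose that the centre of a divisorial valuation $v$ has codimension at least $2$, that the variety is smooth at its generic point, and that $g$ has order at most $\mu$ there. Then $v(g)\le\mu(A(v)-1)$.
\end{lemma}
\begin{proof}
The valuation is reached by repeatedly blowing up its centre \cite[Lemma 2.45]{KM}. At the generic points of the successive centres, the order of the strict transform of $g$ does not increase. So each blow-up contributes at most $\mu$ times its exceptional divisor to $\dv g$, and at least once this divisor to the relative canonical class.
\end{proof}

\section{Residual intersections}\label{sec:res}
In this section we study singularities along subvarieties of large dimension. We use Pukhlikov's construction of the residual intersection with a cone.

\subsection{The multiplicity bound}
In characteristic zero the next lemma is due to Pukhlikov \cite{Puk02}. We give a proof that needs no transversality, because the Gauss map may be inseparable.

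\begin{lemma}\label{lem:mult}
Let $Y\subset\PP^{N+1}$ be a hypersurface of degree $d\ge2$ whose singular locus has dimension $s\geq -1$, and let $1\le j<N-s$. Let $Z$ be an effective cycle on $Y$ that is rationally equivalent to $eH^j$. Then
$$\dim\{y\in Y^{sm}:\mult_yZ>e\}\le s+j.$$
\end{lemma}
\begin{proof}
Otherwise there is an irreducible projective $S\subset Y^{sm}$ of dimension $j$ along which $\mult Z>e$. Write $Y=\{G=0\}$ and take general $o_1,\dots,o_j\in k^{N+2}$. A point of the total space of $\cO_S(1)^{\oplus j}$ is a tuple $(w,\tau_1,\dots,\tau_j)$ up to a scalar, where $w\in k^{N+2}$ represents a point of $S$. Put
$$w_0=w,\qquad w_i=w_{i-1}+\tau_io_i,\qquad Q_i=(G(w_i)-G(w_{i-1}))/\tau_i.$$
The scheme $R=\{Q_1=\dots=Q_j=0\}$ is finite and flat of degree $(d-1)^j$ over $S$. The vector $w_j$ defines a morphism $\varphi:R\to Y$, and $\varphi^*\cO(1)$ is the pull-back of $\cO_S(1)$.

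\step{Step 1. We have $\varphi(R)\subset Y^{sm}$, and $\varphi^{-1}(Z)$ is finite.}
Let the $o_i$ vary. If $w_{i-1}$ is a smooth point, the pairs $(\tau_i,o_i)$ with $Q_i=0$ form two pieces. The piece $\tau_i\neq0$ has dimension $N+2$, and is parametrized by $\tau_i$ and an arbitrary point $w_i$ of the cone over $Y$. The piece $\tau_i=0$ has dimension $N+1$. Hence reaching a singular point imposes at least $N-s>j$ conditions. The requirement $w_j\in Z$ imposes at least $j$ conditions: look at the last non-zero $\tau_i$, if there is one. Since $\dim S=j$, the claim follows.

Thus $\varphi^*Z$ is an effective zero-cycle of degree $e(d-1)^j\deg S$.

\step{Step 2. The points with $\tau=0$.}
Let $(w,0)\in R$, and choose $o_0$ not tangent to $Y$ at $w$. Near this point, the equation $G(w_j+\tau_0o_0)=0$ defines a variety $U$, smooth of relative dimension $j$ over $S$, with a map $\psi:U\to Y$. We regard $S$ as the zero section of $U$. The equation has the form $\sum_{i\ge1}\tau_iQ_i+\tau_0\cdot(\text{unit})=0$, so $R$ is cut out in $U$ by the $Q_i$.

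By Step 1, $\psi^{-1}(Z)$ has dimension $j$ near our point, so $\psi^*Z$ is an effective cycle. It contains $S$ with coefficient larger than $e$. Indeed, this coefficient is a local intersection number of $Z$ with a general fibre of $U\to S$, and is therefore at least the multiplicity of $Z$ \cite[Corollary 12.4]{Ful}. Hence the coefficient of $(w,0)$ in $\varphi^*Z=Q_1\cdots Q_j\cdot\psi^*Z$ exceeds $e$ times its coefficient in $Q_1\cdots Q_j\cdot[S]$.

On $S$ the $Q_i$ are sections of $\cO(d-1)$. Summing over the points $(w,0)$ gives $\deg\varphi^*Z>e(d-1)^j\deg S$, a contradiction.
\end{proof}

\subsection{Tangent lines}
We identify a point $(w,P)$ of the bundle $\PP(T_X)$ of tangent directions with a pointed line in $\PP^{n+1}$.

\begin{lemma}\label{lem:lines}
Let $g$ be a form of degree $m$. Let $\cL\subset\PP(T_X)$ be closed and irreducible, of dimension at least $n+1$. If $v^P_1(g)>m$ on $\cL$, then $g$ vanishes on $X\cap\ell$ for every line $\ell$ in $\cL$.
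\end{lemma}
\begin{proof}
If $\ell\subset X$, then $g|_\ell$ has a zero of order more than $m$, so it vanishes. Otherwise, choose $o\in\ell\smallsetminus X$. Passing through $o$ is locally given by $n$ equations. So our pointed line lies on a complete curve $C\subset\cL$ of lines through $o$.

The equation of $X$, evaluated at $w+\tau o$, defines a curve in the total space of $\cO_C(1)$ that is finite over $C$. Every point of $X\cap\ell$ other than the marked one comes from a component with $\tau\not\equiv0$. On the normalization of such a component, $\tau$ is a section of a line bundle $L$ of positive degree, and $g(w+\tau o)$ is a section of $L^m$.

Near a zero of $\tau$, choose an affine chart with $o$ at infinity and linear \'etale coordinates on $X$. In these coordinates the point $w+\tau o\in X$ is obtained from $w$ by a displacement in the direction $P$, proportional to $\tau$. Since $v^P_1(g)>m$, Taylor's formula shows that $\tau^{m+1}$ divides $g(w+\tau o)$. Comparing degrees, $g(w+\tau o)\equiv0$.
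\end{proof}

\begin{prop}\label{prop:lin}
Let $\fa$ be a pencil of degree $m$. Let $\cL\subset\PP(T_X)$ be closed and irreducible, with image $W\subset X$ of dimension at least $4$. Assume that $v_1^P(\fa)>m$ on $\cL$, and that the general fibre $\cL_w$ is a linear subspace of codimension two. Then there is a linear section $B\supset W$ of codimension two with $\cL_w=\PP(T_wB)$ for general $w\in W$.
\end{prop}
\begin{proof}
We have $\dim\cL\ge n+1$. Let $T$ be the union of the lines in $\cL$. It is irreducible, and $\fa$ vanishes on $T\cap X$ by Lemma \ref{lem:lines}. So $\dim T\le n-1$.

The lines of $\cL_w$ sweep out a linear space $T_w\cong\PP^{n-2}$ inside the tangent hyperplane at $w$. Since the Gauss map is finite, a given space equals $T_w$ for an at most two-dimensional set of points $w$. Thus $T$ contains a two-dimensional family of linear spaces of dimension $n-2$. Hence $\dim T=n-1$, and a general point of $T$ lies on infinitely many of these spaces. So $T$ is a cone with vertex at its general point, and is therefore linear. Take $B=T\cap X$. It is smooth at a general $w\in W$, and its embedded tangent space there contains $T_w$, hence equals it.
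\end{proof}

\begin{cor}\label{cor:lin}
An irreducible $W\subset X$ of codimension two with $\mult_W\fa>m/2$ is a linear section.
\end{cor}
\begin{proof}
For $P$ tangent to $W$ at a general point we have $v_1^P(\fa)\ge2\mult_W\fa$. Apply the proposition to the closure of the set of these directions.
\end{proof}

\section{Newton polyhedra of pencils}\label{sec:local}
In this section we prove the local estimates, Propositions \ref{prop:three} and \ref{prop:rel}. The method is the degeneration to monomial ideals of \cite{dFEM,TW}.

\subsection{Areas of slices}
Given positive weights $\omega$, we order monomials by weight and break ties lexicographically. The initial monomial of a power series is its smallest one. We denote by $\Newt(I)\subset\R^N_{\geq0}$ the convex hull of the initial exponents of the elements of an ideal $I$. It is closed and stable under adding $\R^N_{\ge0}$.

\begin{lemma}\label{lem:round}
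Let $u\in\Newt(I)$ and $s\ge N$. Then $I^{\lfloor s\rfloor-N}$ has an element whose initial exponent is at most $su$ in each coordinate. Consequently, if $(a,\dots,a)\in\frac1r\Newt(I^r)$ then $\fpt(I)\ge1/a$.
\end{lemma}
\begin{proof}
Write $u$ as a convex combination, with coefficients $\mu_i$, of the initial exponents of $f_0,\dots,f_N\in I$. Take $\prod f_i^{\lfloor s\mu_i\rfloor}$.
\end{proof}

The following is the analogue for $F$-pure thresholds of the two-dimensional case of \cite{DP}.

\begin{lemma}\label{lem:plane}
Let $\fa=(g_1,g_2)\subset k[[x,y]]$ have order $\mu>0$ and colength at most $m^2$. Then $\mu\le m$ and $\fpt(\fa)\ge1/\mu+\mu/m^2\ge2/m$.
\end{lemma}
\begin{proof}
The colength is at least $\mu^2$, so $\mu\le m$. Use equal weights, and coordinates in which $x^\mu$ is an initial monomial of $\fa$. Suppose that $(a,a)\notin\frac1r\Newt(\fa^r)$. A separating line has intercepts $\alpha\le\mu$ and $\beta$, with $1/a\ge1/\alpha+1/\beta$. The colength of $\fa^r$ is at most $m^2r(r+1)/2$, so $\alpha\beta\le m^2(1+1/r)$. Hence $(1+1/r)/a\ge1/\alpha+\alpha/m^2\geq1/\mu+\mu/m^2$. Let $r\to\infty$ and use Lemma \ref{lem:round}.
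\end{proof}

In the rest of the section $R=k[[x,y,z]]$, $\fa=(g_1,g_2)\subset\fm$, and $m\ge1$.

\begin{lemma}\label{lem:area}
For every $\delta>0$ there is $r$, depending only on $\delta$, with the following property. Let $\xi\in R$ have weighted order at least $\rho$, where $\omega_i\le2\rho$ for all $i$. Suppose that $L=\length R/(\fa,\xi)$ is finite, and put $\Gamma=\frac1r\Newt(\fa^r)$. Then for $s\ge\rho$, the proportion $\theta(s)$ of the triangle $\Delta_s=\{u\ge0:\omega\cdot u=s\}$ that lies outside $\Gamma$ satisfies
$$\theta(s)\le(1+\delta)\frac{L\omega_1\omega_2\omega_3}{\rho s^2}.$$
\end{lemma}
\begin{proof}
The element $\xi$ is regular on $M=R/\fa^r$, and $M/\xi M$ has length $Lr(r+1)/2$. Let $M_a\subset M$ be the image of the series of weighted order at least $a$. It has finite colength, so $M_a/\xi M_a$ has the same length as $M/\xi M$. Since $\xi M_a\subset M_{a+\rho}$, at most $Lr(r+1)/2$ monomials with weight in $[a,a+\rho)$ are not initial monomials of $\fa^r$.

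If $u\notin\Gamma$, then $\lfloor ru\rfloor$ is not an initial exponent, and its weight is within $6\rho$ of $r\,\omega\cdot u$. The function $\theta$ is non-increasing. Estimating the volume of $\{u\notin\Gamma:(1-\eta)s\le\omega\cdot u\le s\}$ from both sides, we get
$$\theta(s)\frac{\eta(1-\eta)^2s^3}{2\omega_1\omega_2\omega_3}\le\frac1{r^3}\Big(\frac{\eta sr}\rho+7\Big)\frac{Lr(r+1)}2 .$$
Take $\eta$ small, and then $r$ large.
\end{proof}

We combine this with the following case of the Winternitz--Gr\"unbaum inequality \cite{Gru}.

\begin{lemma}\label{lem:tri}
A line through the centroid of a triangle leaves at least $4/9$ of the area on each side. Equality holds only for the corner cut off by a line parallel to a side.
\end{lemma}
\begin{proof}
The line cuts off a corner whose sides are fractions $a,b\in[\frac12,1]$ of the original ones, with $1/a+1/b=3$. So $4/9\le ab\le1/2$, and $ab=4/9$ only if $a=b$.
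\end{proof}

\subsection{Pencils on a threefold}
Put $\sigma=10^{-3}$.

\begin{prop}\label{prop:three}
There are absolute constants $0<\eps<\sigma$ and $c_0>2$ with the following property. Suppose that $\length R/(\fa,\ell)\le m^2$ for a general linear form $\ell$. Then:
\begin{enumerate}
\item At most one direction $P$ satisfies $v^P_\eps(\fa)>(1+3\eps/4)m$.
\item If there is no such direction, then either $\fpt(\fa)\ge c_0/m$, or the ideal $\fd$ generated by the Hasse derivatives of $g_1,g_2$ of order at most $2\sigma m$ satisfies $\fpt(\fd)\ge3/((1+\sigma)m)$.
\end{enumerate}
\end{prop}

The constant $\eps$ comes from the next lemma.

\begin{lemma}\label{lem:convex}
Let $\eps>0$ be small enough and let $\omega=(1+\eps,1+\eps,1)$. Let $\Gamma\subset\R^3_{\ge0}$ be closed, convex and stable under adding $\R^3_{\ge0}$. Assume that
\begin{enumerate}
\item[(a)] $\theta(s)\le(1+\eps)^3/s^2$ for all $s\ge1$;
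\item[(b)] $2u_1+2u_2+u_3\ge1+\sigma$ on $\Gamma$;
\item[(c)] $\Gamma$ has a point with $u_1+u_2\le3/4+\eps$ and $u_3\le2$.
\end{enumerate}
Then $(\frac12-\eps)(1,1,1)\in\Gamma$.
\end{lemma}
\begin{proof}
Take counterexamples with $\eps\to0$, together with separating linear forms, and pass to a limit along a subsequence. We get a set $\Gamma$ that satisfies (b) and (c) with $\eps=0$. By convergence of volumes and monotonicity of $\theta$, it satisfies $\theta(s)\le1/s^2$ for $s>1$. Moreover, $w\cdot u\ge1/2$ on $\Gamma$ for some $w\ge0$ with $\sum w_i=1$.

Since $\Gamma$ meets $\Delta_s$ for all $s>1$, we have $\max w_i\ge1/2$. The equation $w\cdot u=1/2$ defines a line through the centroid of $\Delta_{3/2}$, and $\theta(3/2)\le4/9$. By Lemma \ref{lem:tri}, the two largest coordinates of $w$ are equal. So $\Gamma\subset\{u_i+u_j\ge1\}$ for some $i\neq j$. The complement of this region takes up exactly $1/s^2$ of $\Delta_s$, so $\Gamma$ is the whole region. If $\{i,j\}=\{1,2\}$, this contradicts (c). Otherwise $(0,0,1)\in\Gamma$, which contradicts (b).
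\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:three}]
(1) Suppose that the $x$-axis and the $z$-axis are two such directions. By averaging, $\fa$ has order more than $s=(1+3\eps/4)m$ for the weights $(1+\eps/2,1+\eps,1+\eps/2)$. So $\theta(s)=1$. Lemma \ref{lem:area}, with $\xi=\ell$, $\rho=1+\eps/2$ and $\delta\to0$, gives $s^2\le(1+\eps/2)(1+\eps)m^2$. This is false.

(2) Let $\mu$ be the order of $\fa$.

\step{Case 1: $\mu\le(1-\eps^2)m$.}
Restrict to a general plane and apply Lemma \ref{lem:plane}.

\step{Case 2: $\mu>(1-\eps^2)m$, and $v_1^P(\fa)>(1+\sigma)m$ for some $P$.}
Take $P$ to be the $z$-axis, $\omega=(1+\eps,1+\eps,1)$ and $\Gamma=\frac1{rm}\Newt(\fa^r)$. Condition (a) of Lemma \ref{lem:convex} holds by Lemma \ref{lem:area}, and (b) holds by the choice of $P$. An element of $\fa$ of least weighted order gives a point $u\in\Gamma$ with $\omega\cdot u\le1+3\eps/4$ and $\sum u_i\ge1-\eps^2$. This implies (c). By Lemmas \ref{lem:convex} and \ref{lem:round}, $\fpt(\fa)\ge2/((1-2\eps)m)$.

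\step{Case 3: $\mu>(1-\eps^2)m$, and $v_1^P(\fa)\le(1+\sigma)m$ for all $P$.}
Blow up the origin. Near a point $P$ of the exceptional divisor use coordinates $(x/z,y/z,z)$ centred at $P$. For some $i$, the function $g_i/z^\mu$ has order $e=v^P_1(\fa)-\mu\le2\sigma m$ at $P$. So one of its Hasse derivatives of order $e$ is a unit. By the chain rule, the derivatives of $g_i$ of order at most $e$ in the new coordinates lie in $\fd\cO_P$. By the Leibniz rule, $z^{\mu+e}\in\fd\cO_P$. This holds at every $P$, so $\fm^{\lfloor(1+\sigma)m\rfloor}$ is integral over $\fd$.
\end{proof}

\subsection{Pencils on a family of surfaces}
The next statement plays the role of Corti's inequality \cite{Cor}. Here $z$ is the parameter of the family.

\begin{prop}\label{prop:rel}
Let $1<c<2$, $e\ge0$ and $\lambda>ec^2/(4-c^2)$. There is $r_0=r_0(c,e,\lambda)$ with the following property. Suppose that $\lambda\tau$ is a positive integer and that
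$$\length R/(\fa,\xi)\le(\lambda+e)\tau m^2\quad\text{for some }\xi\in(x,y,z^{\lambda\tau}).$$
Then for $q\ge r_0m$, some product of $\lfloor cq/m\rfloor-r_0$ factors $g_i$ contains a monomial $x^{a_1}y^{a_2}z^{a_3}$ with $a_1,a_2<q$ and $a_3\le\lambda\tau q$.
\end{prop}
\begin{proof}
Apply Lemma \ref{lem:area} with $\rho=\lambda\tau$, $\omega=(\rho,\rho,1)$ and $s=3\rho m/c$. For a suitable $\delta=\delta(c,e,\lambda)$ we get
$$\theta(s)\le(1+\delta)(1+e/\lambda)c^2/9<4/9.$$
By Lemma \ref{lem:tri}, the centroid $\frac mc(1,1,\rho)$ lies in $\frac1r\Newt(\fa^r)$. By Lemma \ref{lem:round}, with $r_0=4r+2$, the ideal $\fa^{\lfloor cq/m\rfloor-r_0}$ has an element with initial exponent at most $(q-1)(1,1,\rho)$. Then one of its generators contains a monomial in the same range.
\end{proof}

\section{Hasse derivatives}\label{sec:der}
In this section we bound the valuation and the degree of a derivative. Let $x$ be a separating transcendence basis of a function field $K/k$. The Hasse derivatives are defined by $f(x+\xi)=\sum_a\partial^{(a)}f\cdot\xi^a$. If all $a_i<q$, then $\partial^{(a)}$ is $K^q$-linear.

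The first lemma is a relative form of the argument that $F$-pure pairs are log canonical \cite{HW}. For relative Cartier operators see also \cite{PSZ}.

\begin{lemma}\label{lem:cauchy}
Split the basis as $x=(x_S,x_T)$. Let $v$ be a positive multiple of a divisorial valuation of $K$ that is non-negative on $x_T$. Put $\alpha=v(dx)$ and $\alpha_S=v(dx_S)$, where the second top form is taken on the field $k(x_S)$. Here we assume that $v$ is non-trivial on $k(x_S)$, or else that $S=\emptyset$ and $\alpha_S=0$. Then for $f\in K$ and $a\in[0,q)^T$,
$$v(\partial^{(a)}f)\ge v(f)-(q-1)(\alpha-\alpha_S).$$
In particular, $\alpha_S\le\alpha$.
\end{lemma}
\begin{proof}
Let $y_1$ be a uniformizer, and let $y_2,y_3,\dots$ lift a separating transcendence basis of the residue field. The monomials $y^b$ with $0\le b_i<q$ form a basis of $K$ over $K^q$, and $v(\sum c_by^b)=\min v(c_by^b)$ for $c_b\in K^q$. Let $\pi:K\to K^q$ be the coefficient of $y^0$. Write $dx=J\,d\log y$, so that $v(J)=\alpha$. Put $\Phi=\partial^{(q-1,\dots,q-1)}$. Since the Cartier operator does not depend on the coordinates, $\Phi(f)=\pi(fJ)/J^q$. Hence
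$$v(\Phi f)\ge v(f)-(q-1)\alpha.$$
Moreover, the bases $y^b$ and $y^{-b}J^{q-1}$ are dual for the pairing $(f,g)\mapsto\Phi(fg)$.

Apply the last observation to $k(x_S)$. We get dual bases $e_b,e_b^*$ of this field with $v(e_b)+v(e_b^*)=(q-1)\alpha_S$. Let $\Phi_T$ be the derivative of order $q-1$ in each variable of $x_T$. Then $\Phi_Tf\in K^q[x_S]$, and its expansion in the basis $e_b$ is
$$\Phi_Tf=\sum_b\Phi(fe_b^*)e_b.$$
This proves the estimate for $\Phi_T$. In general, with $a'_i=q-1-a_i$,
$$\partial^{(a)}f=\sum_{b\le a'}\binom{a'}b(-x_T)^{a'-b}\,\Phi_T(x_T^bf).$$
The last assertion is the case $f=1$, $a=0$.
\end{proof}

The second lemma uses Fedder's device \cite{Fed} of multiplying by $G^{q-1}$.

\begin{lemma}\label{lem:deg}
Let $G,f\in k[t][x_0,\dots,x_N]$, and let $\deg$ denote the degree in $x$. Suppose that $G$ is irreducible of degree $d$, and that $G_0=\partial G/\partial x_0\neq0$. On $\{G=0\}$ use the basis $(t,x_1,\dots,x_N)$. Then for every derivative in $x_1,\dots,x_N$ with all $a_i<q$, the function $G_0^q\partial^{(a)}f$ is a polynomial of degree at most $\deg f+q(d-1)$.
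\end{lemma}
\begin{proof}
Work in $K[\zeta,\xi_1,\dots,\xi_N]/(\zeta^q,\xi_1^q,\dots,\xi_N^q)$. Let $x_0+\eta(\xi)$ be the Taylor expansion of $x_0$. Then $\eta^q=0$ and $G(x_0+\zeta,x+\xi)=(\zeta-\eta)U(\zeta)$, with $U(\eta)^q=G_0^q$. For any polynomial $P$, the coefficient of $\zeta^{q-1}$ in $(\zeta-\eta)^{q-1}P(\zeta)$ is $P(\eta)$. Hence the coefficient of $\zeta^{q-1}\xi^a$ in $(G^{q-1}G_0f)(x_0+\zeta,x+\xi)$ is $G_0^q\partial^{(a)}f$. This coefficient is a polynomial of the required degree.
\end{proof}

\section{Extending estimates across a small set}\label{sec:ext}
In this section we prove the substitute for Nadel vanishing. We need it for families, with a possibly singular special fibre.

\begin{notation}
Let $\cX=\{G=0\}\subset\PP^{N+1}\times\A^1_t$ be integral and flat over $\A^1$, with fibres of degree $d\le N+1$. Let $\cX_0$ be the fibre $t=0$. Let $\Sigma\subset\cX_0$ be a closed set of dimension at most $3$ that contains the singular locus of $\cX_0$. Let $v$ be a divisorial valuation with $v(t)>0$.
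\begin{itemize}
\item A \emph{frame} is a basis $X_\infty,X_0,\dots,X_N$ of the linear forms over $k$. We put $x_i=X_i/X_\infty$ and $G_0=\partial G/\partial x_0$.
\item For a general frame we put $\hat A=v(dt\wedge dx_1\wedge\dots\wedge dx_N)$ and $A=\hat A-v(G_0)$. Thus $A$ is the log discrepancy of $v$ over $\cX$, and $\hat A-A$ is the least value of a partial derivative of $G$ along the fibres. Neither depends on the frame.
\item For $i<N$ we put $A_i=v(dt\wedge dx_1\wedge\dots\wedge dx_i)$, computed in $k(t,x_1,\dots,x_i)$. These are integers. By Lemma \ref{lem:cauchy}, $v(t)=A_0\le A_3\le A_{N-3}\le\hat A$. We put $\beta=A_{N-3}-v(t)$.
\end{itemize}
\end{notation}

\begin{definition}
Consider a triple $(f,q,j)$, where $f$ is a form with coefficients in $k[t]$ and $j\ge0$ is an integer. It \emph{splits} along an arc $\gamma:\Spec k[[z]]\to\cX$, in a given frame, if
$$\ord_\gamma\partial^{(a)}f\le j\ord_\gamma t$$
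for some derivative in $x_{N-2},x_{N-1},x_N$ with $a\in[0,q)^3$.
\end{definition}

\begin{theorem}\label{thm:ext}
Let $0<\delta<1$ and let $N$ be large in terms of $\delta$. Let $\mathcal T$ be a finite set of triples. Suppose that for each arc $\gamma$ centred in $\cX_0\smallsetminus\Sigma$ with $\gamma^*t\neq0$, and each frame in a non-empty open set depending on $\gamma$, some triple of $\mathcal T$ splits. Then some $(f,q,j)\in\mathcal T$ satisfies
$$v(f)\le(j-q)v(t)+qA+\Big(\delta q+\frac{2\deg f}N\Big)\hat A .$$
\end{theorem}

We first prove a statement about ideals.

\begin{prop}\label{prop:vol}
Let $0<\delta<1$ and let $N$ be large in terms of $\delta$. Let $\fb\neq 0$ be an ideal on $\cX$ generated by forms of degree $D\geq1$. Let $h$ be a power of $t$ that is integral over $\fb$ at every point of $\cX_0\smallsetminus\Sigma$. Then for a general frame,
$$v(\fb)-v(h)\le\frac DN(\beta+\delta\hat A).$$
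\end{prop}

\begin{proof}[Idea of the proof]
We regard $\cX$ as a hypersurface over the valuation ring of $k(t,x_1,x_2,x_3)$. This makes $\Sigma$ finite. We then count the generators, over this ring, of the module of polynomials modulo those of large value.
\renewcommand{\qedsymbol}{}
\end{proof}

\begin{proof}
Put $\lambda=v(\fb)-v(h)$. We may assume that $\lambda>0$. Let $O$ be the valuation ring of $v$ in $k(t,x_1,x_2,x_3)$, and let $\kappa$ be its residue field. Since $O$ is a discrete valuation ring, the number of generators of a finite $O$-module does not increase under passing to subquotients. For an $O$-module $M$ of functions, write $M_{<s}=M/\{f\in M:v(f)\ge s\}$.

\step{Step 1. The upper bound.}
Substituting $X_i=x_iX_\infty$ for $i=1,2,3$ in $G$, we get a hypersurface $\cY\subset\PP^{N-2}_O$, flat over $O$, with a map $\cY\to\cX$. For a general frame, $\Sigma$ does not meet $\{X_\infty=X_1=X_2=X_3=0\}$. So the preimage of $\Sigma$ in the special fibre of $\cY$ misses the hyperplane $X_\infty=0$, and is finite.

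We also write $\fb$ for $\fb\cO_\cY$. There is $r_0$ such that the following hold for all $r$.
\begin{itemize}
\item We have $h^{r+r_0}\in\fb^r$ near $\cX_0\smallsetminus\Sigma$. This follows from integral dependence.
\item We have $H^1(\cY,\fb^r(rD+r_0))=0$. Indeed, $\bigoplus_r\fb^r(rD)$ is a quotient of a polynomial algebra over $\cO_\cY$. So it is a coherent sheaf on a projective space over a polynomial ring over $O$, and Serre vanishing applies.
\end{itemize}
Let $\mathcal Q_r\subset\cO_\cY/\fb^r$ be the subsheaf generated by $h^{r+r_0}$. Its support is proper with finite special fibre, hence finite over $O$. The module $H^0(\mathcal Q_r(rD+r_0))$ is a subquotient of $H^0(\cO_\cY(rD+r_0))$. So it is generated by
$$h_r=(1+o(1))\frac{d(rD)^{N-3}}{(N-3)!}$$
elements.

Let $y\in\cY$ be the centre of $v$, and put $\lambda_r=r\lambda-r_0v(h)$. If $fh^{r+r_0}\in\fb^r$ at $y$, then $v(f)\ge\lambda_r$. So $(\cO_{\cY,y})_{<\lambda_r}$ is a quotient of the stalk of $\mathcal Q_r$ at $y$. It is killed by a power of $t$, so it is also a quotient of $H^0(\mathcal Q_r(rD+r_0))$. We conclude that $O[x_4,\dots,x_N]_{<\lambda_r}$ is generated by $h_r$ elements.

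\step{Step 2. The last three variables.}
Put $P=O[x_4,\dots,x_{N-3}]$, a polynomial ring in $N'=N-6$ variables. Consider $f=\sum_{a\in[0,q)^3}f_ax^a$, where $f_a\in P$ and $x=(x_{N-2},x_{N-1},x_N)$. Then
$$f_a=\sum_b\binom ba(-x)^{b-a}\partial^{(b)}f,$$
so $v(f_a)\ge v(f)-q\hat A$ by Lemma \ref{lem:cauchy}. Let $\nu(s)$ be the number of generators of $P_{<s}$. By Step 1,
\begin{equation}\label{eq:count}
q^3\,\nu(\lambda_r-q\hat A)\le h_r .
\end{equation}

\step{Step 3. The lower bound.}
Let $s>0$ and $\beta'>\beta$. Let $\fc_s\subset P\otimes\kappa$ be the reduction of the ideal $\{f\in P:v(f)\ge s\}$. Then $\nu(s)$ is at least the colength of $\fc_s$. We form Newton polyhedra using lexicographically leading terms; the first assertion of Lemma \ref{lem:round} holds for these as well.

Suppose that the reduction of $f\in P$ has leading exponent $a$, with all $a_i<q$. Then $\partial^{(a)}f$ reduces to a non-zero constant, so it has value $0$. Lemma \ref{lem:cauchy}, applied in $k(t,x_1,\dots,x_{N-3})$, gives $v(f)\le q(A_{N-3}-A_3)\le q\beta$.

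It follows that $\frac s{\beta'}(1,\dots,1)\notin\Newt(\fc_s)$. Otherwise Lemma \ref{lem:round} would give
$$(\lfloor(q-1)\beta'/s\rfloor-N')s\le q\beta$$
for all large $q$. So $\Newt(\fc_s)$ misses a simplex $\{u\geq0:w\cdot u<s/\beta'\}$ with $w\ge0$ and $\sum w_i=1$. The colength of $\fc_s$ is at least the volume of this simplex. By the inequality of arithmetic and geometric means,
$$\nu(s)\ge\frac{(N's/\beta')^{N'}}{N'!}.$$

\step{Step 4. Comparison.}
Put $\eta=\delta/16$, $\beta'=\beta+\delta\hat A/4$ and $u=N'\lambda/D$. In \eqref{eq:count} take $r=\lceil q\hat A/(\eta\lambda)\rceil$ and let $q\to\infty$. We obtain
$$\Big(\frac{\eta u}{\hat A}\Big)^3\Big(\frac{(1-\eta)u}{\beta'}\Big)^{N'}\le d .$$
Suppose that the proposition fails and that $N\ge24/\delta$. Since $\beta\le\hat A$, we get $u\ge\beta+\delta\hat A/2$, and hence $u/\beta'\ge1+\delta/5$. Therefore
$$(\delta^2/32)^3(1+\delta/8)^{N-6}\le N+1.$$
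This is false for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ext}]
Assume that the inequality fails for all the triples. The number $\beta$ takes finitely many values, so it is constant on some Zariski dense set of general frames. For each frame in this set, each triple and each $a\in[0,q)^3$, put $s=G_0^q\partial^{(a)}f$. By Lemma \ref{lem:deg} we may regard $s$ as a form of degree $D_s=\deg f+qN$. By Lemma \ref{lem:cauchy},
$$v(s)-jv(t)\ge v(f)-q(A-A_{N-3})-jv(t)>\frac{D_s}N(\beta+\delta\hat A).$$
Let $D$ be a common multiple of the numbers $D_s$ and let $h$ be a large power of $t$. Let $\fb$ be generated by all the forms $h\cdot(s/t^j)^{D/D_s}$. Then $v(\fb)-v(h)>\frac DN(\beta+\delta\hat A)$.

Let $\gamma$ be an arc as in the theorem. For a general frame, $X_\infty$ and $G_0$ are units at its centre. So the splitting assumption gives $\ord_\gamma\fb\le\ord_\gamma h$. By the valuative criterion, $h$ is integral over $\fb$ at each point of $\cX_0\smallsetminus\Sigma$. This contradicts Proposition \ref{prop:vol}.
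\end{proof}

For the constant family we obtain the following.

\begin{cor}\label{cor:ext}
Let $0<\delta<1$ and let $n$ be large in terms of $\delta$. Let $\Sigma\subset X$ be closed of dimension at most $3$, and let $v$ be a divisorial valuation over $X$.
\begin{enumerate}
\item Suppose that for each $y\notin\Sigma$ we are given a pair $(f,q)$, such that the restriction of the form $f$ to some three-dimensional linear section, smooth at $y$, is not in $\fm_y^{[q]}$. Then one of these pairs satisfies
\begin{equation}\label{eq:ext}
v(f)\le\Big(q+2\delta q+\frac{4\deg f}n\Big)A(v).
\end{equation}
\item If $\fb$ is generated by forms of degree $n-1$ with no common zero outside $\Sigma$, then $v(\fb)\le2A(v)$.
\end{enumerate}
\end{cor}
\begin{proof}
Take $\cX=X\times\A^1$ and extend $v$ by $v(\sum f_it^i)=\min(v(f_i)+i)$. Then $A=\hat A=A(v)+1\le2A(v)$ and $\beta\le A(v)$.

The assumption in (1) says that $\partial^{(a)}f(y)\ne0$ for some frame and some $a\in[0,q)^3$. This condition is open in $y$ and in the frame. So finitely many pairs suffice, and Theorem \ref{thm:ext} applies with $j=0$. For (2), use Proposition \ref{prop:vol} with $h=1$ and $\delta=1/2$.
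\end{proof}

\section{Proof of Theorem \ref{C}}\label{sec:C}
Let $\eps$ and $c_0$ be as in Proposition \ref{prop:three}. Fix $2<c_1<c<c_0$ with $c_1\le2.1$. Raising $g_1,g_2$ to the same power changes neither the assumption nor the conclusion. So we may assume that $2\sigma m<q_0\le4\sigma m$ for some power $q_0$ of $p$.

Let $\cD\subset\PP(T_X)$ be the closed set where $v^P_\eps(\fa)>(1+3\eps/4)m$. Let $\Sigma\subset X$ be the closed set of points $y$ such that
$$\mult_yZ_\fa>m^2,\quad\text{or}\quad\ord_yg_1>m,\quad\text{or}\quad\dim\cD_y\ge n-3 .$$

\step{Step 1. We have $\dim\Sigma\le3$.}
By Lemma \ref{lem:mult}, the first two conditions define a set of dimension at most $1$. So if the claim fails, there is an irreducible closed $\cL\subset\cD$ whose image $W$ has dimension at least $4$ and whose fibres have dimension at least $n-3$.

For general $w\in W$, apply Proposition \ref{prop:three}(1) to a general three-dimensional linear section through $w$. It shows that a general plane in $\PP(T_wX)$ meets $\cL_w$ in at most one point. Hence $\cL_w$ is linear of codimension two. Since $v^P_1\ge v^P_\eps$, Proposition \ref{prop:lin} gives a linear section $B=\{\ell_1=\ell_2=0\}$ with $\cL_w=\PP(T_wB)$.

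Let $b=\mult_B\fa$, and let $g\in\{g_1,g_2\}$ have multiplicity $b$ along $B$. The powers of $(\ell_1,\ell_2)$ in the coordinate ring of $X$ are primary. So $g=\sum\ell_1^i\ell_2^{b-i}h_i$, where $\deg h_i=m-b$ and some $h_i|_B$ is non-zero. By Lemma \ref{lem:mult} applied to $B$, this restriction has order at most $m-b$ at a general $w\in W$. For a general $P\in\PP(T_wB)$ we get
$$v^P_\eps(g)\le(1+\eps)b+(m-b)\le(1+3\eps/4)m.$$
This contradicts $\cL\subset\cD$.

\step{Step 2. If $\fa$ vanishes at $y\notin\Sigma$, then Proposition \ref{prop:three}(2) applies on a general three-dimensional linear section through $y$.}
Let $\Pi\subset T_yX$ be the tangent space of the section. A general $\PP(\Pi)$ misses $\cD_y$. So we only have to exclude pairs $P\subset\Pi$ for which restriction raises $v^P_\eps(\fa)$ above $(1+3\eps/4)m$.

For such a pair, $P$ lies on the tangent cone of $g_1$, because $\ord_yg_1\le m$. This is one condition. Next, since $\eps<1$, the weighted initial form of $g_i$ is a well-defined polynomial on $P\oplus T_yX/P$. For some $i$ it must vanish on $P\oplus\Pi/P$. So the plane $\Pi/P$ lies in the zero set of a non-zero homogeneous form on $T_yX/P$ that depends only on $P$ and $i$. This is at least two more conditions. The variety of pairs $P\subset\Pi$ has relative dimension $2$ over the Grassmannian, so a general $\Pi$ occurs in no such pair.

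\step{Step 3. End of the proof.}
Suppose that $v(\fa)>mA(v)/c_1$. For each $y\notin\Sigma$ we find a pair $(f,q)$ as in Corollary \ref{cor:ext}(1) that violates \eqref{eq:ext}. Here $\delta$ is a small absolute constant and $q$ is large. Take a general frame, and the corresponding three-dimensional section through $y$. By Step 2 there are two cases.

In the first case, which includes the points where $\fa$ does not vanish, $\fpt(\fa)\ge c_0/m$ on the section. We take for $f$ a suitable product of $\lfloor cq/m\rfloor$ factors $g_i$. Then $\deg f\le cq$ and $v(f)\ge(c/c_1-o(1))qA(v)$. This violates \eqref{eq:ext}.

In the second case, $\fpt(\fd)>2.99/m$. The ideal $\fd$ is generated by the restrictions of forms $G_0^{q_0}\partial^{(a)}g_i$ with $|a|<q_0$, where $G$ is the equation of $X$. By Lemmas \ref{lem:deg} and \ref{lem:cauchy}, these forms have degree at most $m(1+4\sigma n)$ and value at least
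$$v(\fa)-q_0A(v)\ge(1/2.1-4\sigma)mA(v).$$
We take for $f$ a suitable product of $\lfloor2.99\,q/m\rfloor$ of them. Then $v(f)\ge1.4\,qA(v)$, while $4\deg f/n\le(12/n+0.05)q$. This again violates \eqref{eq:ext}. \qed

\begin{cor}\label{cor:can}
If $\mult_B\fa\le m/2$ for all linear sections $B$ of codimension two, then
$$2v(\fa)\le m(A(v)-1)$$
for all divisorial valuations $v$.
\end{cor}
\begin{proof}
We may assume that $\fa$ vanishes on the centre $W$ of $v$. If $W$ has codimension two, use Corollary \ref{cor:lin} and Lemma \ref{lem:can}. If $\dim W\le1$, then $A(v)\ge n-1$ and we use Theorem \ref{C}.

In the remaining case, Lemma \ref{lem:mult} gives $y\in W$ with $\mult_yZ_\fa\le m^2$. Take general linear coordinates $x_1,\dots,x_n$ at $y$. By Lemma \ref{lem:plane} there is $f\in\fa^r$, with $r\ge(2/m-o(1))q$, such that $\partial^{(a)}f(y)\ne0$ for a derivative in $x_{n-1},x_n$ with $a\in[0,q)^2$. Since $\dim W\le n-3$, the valuation $v$ is non-trivial on $k(x_1,\dots,x_{n-2})$. So Lemma \ref{lem:cauchy} applies with $\alpha_S\ge1$, and gives $rv(\fa)\le q(A(v)-1)$.
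\end{proof}

\section{Pencils with a multiple linear section}\label{sec:fib}
In this section we treat the pencils that are not covered by Corollary \ref{cor:can}.

\begin{notation}\label{not:fib}
Let $\fa$ be a pencil of degree $m$. Let $B=\{\ell_1=\ell_2=0\}$ be a linear section of codimension two for which $b=\mult_B\fa$ is maximal. Assume that $b>m/2$.
\begin{itemize}
\item $X'$ is the blow-up of $B$, and $E_B$ is its exceptional divisor. The function $t=\ell_1/\ell_2$ defines a morphism $X'\to\PP^1$. Its fibres $F_s$ are hyperplane sections of $X$, of class $F=H-E_B$. The variety $X'$ is normal, and $-K_{X'}=H+F$.
\item $m'=m-b$ and $D_i=\dv g_i-bE_B\sim m'H+bF$. These divisors are effective and have no common component. We denote by $\fa'$ the ideal of $D_1\cap D_2$.
\item $A'(v)=A(v)-v(I_B)$ is the log discrepancy over $X'$.
\end{itemize}
Restricting to a fibre, we see that $m'\ge0$, and that $g_1/g_2\in k(t)$ if $m'=0$. In the rest of the section we assume that $m'>0$. We put
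$$\Lambda=\frac{2b-m}{m'}>0,\qquad \ex(v)=\frac{v(\fa')}{m'}-A'(v)+1 .$$
\end{notation}

\begin{theorem}\label{thm:fib}
If $\ex(v)>0$, then $v$ is centred in a fibre. If $v_1,\dots,v_r$ are centred in distinct fibres $F_{s_i}$ and $\ex(v_i)>0$, then
$$\sum_i\frac{\ex(v_i)}{v_i(F_{s_i})}<\Lambda .$$
\end{theorem}

We start with an estimate along one fibre. Let $Z_s$ be the part of the cycle $D_1\cdot D_2$ that lies in $F_s$. As a divisor on $F_s$, it is linearly equivalent to $e_sm'^2H$ for some $e_s\ge0$. Since $H$ is nef and $D_1\cdot D_2\cdot H^{n-2}=(m'^2+2m'b)n$, we have
\begin{equation}\label{eq:vert}
\sum_se_s\le3+2\Lambda .
\end{equation}

\begin{lemma}\label{lem:AA}
We have $A(v)\le3A'(v)$ for all $v$.
\end{lemma}
\begin{proof}
The divisor of $\ell_1\ell_2$ on $X$ has normal crossings outside a set of dimension at most $1$. Corollary \ref{cor:ext}(1), with $f=(\ell_1\ell_2)^{q-1}$ and $q$ large, gives $v(I_B)\le2A(v)/3$.
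\end{proof}

\begin{prop}\label{prop:fib}
Let $\delta>0$ and let $n$ be large in terms of $\delta$. Let $1<c<2$, and let $\lambda>e_sc^2/(4-c^2)$ be rational. Then every divisorial valuation $v$ centred in $F_s$ satisfies
$$c\,v(\fa')/m'\le(\lambda-1)v(F_s)+(1+\delta)A'(v).$$
\end{prop}
\begin{proof}
We may assume that $s=0$. Let $G(\ell_1,\ell_2,Y_1,\dots,Y_n)$ be the equation of $X$. Then $\cX=X'\smallsetminus F_\infty$ is the hypersurface $G(tY_0,Y_0,Y_1,\dots,Y_n)=0$. This is a family as in \S\ref{sec:ext}, with $N=n-1$ and $A=A'(v)$. The divisors $D_i$ are given on it by forms $g_i'$ of degree $m'$.

\step{Step 1. We have $\hat A\le7A'(v)$.}
The common zeros on $X$ of $\partial G/\partial Y_1,\dots,\partial G/\partial Y_n$ form the preimage of a line under the Gauss map. By Corollary \ref{cor:ext}(2), one of these derivatives has value at most $2A(v)$. Now use Lemma \ref{lem:AA}.

\step{Step 2. Splitting along arcs.}
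Write $D_1\cdot D_2=Z_0+Z'$. The cycle $Z'\cdot F_0$ on $F_0$ is effective and rationally equivalent to $m'^2H^2$. By Lemma \ref{lem:mult}, there is a closed $\Sigma\subset F_0$ of dimension at most $2$ such that $F_0$ is smooth at each $y\notin\Sigma$, and
$$\mult_y(Z'\cdot F_0)\le m'^2,\qquad\mult_yZ_0\le e_0m'^2 .$$

Let $\gamma$ be an arc centred at such a point $y$, with $\tau=\ord_\gamma t<\infty$. After a reparametrization, which does not affect splitting, $\lambda\tau$ is an integer. Take a general frame. Define $\Spec k[[\xi_1,\xi_2,z]]\to\cX$ by keeping $t,x_1,\dots,x_{N-2}$ equal to their values on $\gamma(z)$, and adding $\xi_1,\xi_2$ to the values of $x_{N-1},x_N$. The surface $z=0$ is the germ of a general two-dimensional linear section of $F_0$ through $y$.

The pull-back of $\fa'$ is the unit ideal or defines a complete intersection curve. The cycle of this curve is the sum of the pull-backs of $Z'$ and $Z_0$. The first meets $z=0$ with multiplicity at most $m'^2$. The second is $\tau$ times a curve in $z=0$ of multiplicity at most $e_0m'^2$. So for a general linear combination $\xi$ of $\xi_1,\xi_2,z^{\lambda\tau}$, the ideal $(\fa',\xi)$ has colength at most $(\lambda+e_0)\tau m'^2$.

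By Proposition \ref{prop:rel}, one of the triples
$$\big((g_1')^i(g_2')^{r-i},\ q,\ \lceil\lambda q\rceil\big),\qquad0\le i\le r=\lfloor cq/m'\rfloor-r_0,$$
splits along $\gamma$. This is trivial in the case of the unit ideal. Note that $r_0$ does not depend on $\gamma$.

\step{Step 3. Conclusion.}
Theorem \ref{thm:ext}, with a small constant $\delta'$, gives
$$r\,v(\fa')\le(\lceil\lambda q\rceil-q)v(t)+qA'(v)+7q\Big(\delta'+\frac4{n-1}\Big)A'(v).$$
Divide by $q$ and let $q\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fib}]
Put $\Lambda_0=(c_1-2)/2$.

\step{Step 1. If $\ex(v)>0$, then $A(v)\ge n-2$ and $A'(v)\ge(n-2)/3$.}
The centre of $v$ on $X'$ is not a divisor. For each fibre, one of the $D_i$ does not contain it. By Lemma \ref{lem:mult}, outside a subset of dimension at most $1$ the fibre is smooth and this $D_i$ has multiplicity at most $m'$. By Lemma \ref{lem:can}, the centre meets the fibre only in that subset. So the centre has dimension at most $2$ on $X'$, and hence on $X$. Now use Lemma \ref{lem:AA}.

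\step{Step 2. The case $\Lambda\le\Lambda_0$.}
Here $b\le3m/4$, so Theorem \ref{C} applies. We have $m/m'=2+\Lambda$ and $v(\fa)=v(\fa')+bv(I_B)$, with $b>m'$. Thus $\ex(v)>0$ would imply
$$A(v)-1<\frac{v(\fa)}{m'}\le\frac{2+\Lambda_0}{c_1}A(v).$$
This contradicts Step 1, so there is no such $v$.

\step{Step 3. The case $\Lambda>\Lambda_0$: valuations centred in fibres.}
Put $\kappa=(3+2\Lambda_0)/(1+\Lambda_0)<3$. Fix $1<c<2$ with $\kappa c^2/(4-c^2)<1$, and put $\delta=(c-1)/2$. These are absolute constants.

Let $\lambda_i=\ex(v_i)/v_i(F_{s_i})$, and suppose that $\sum\lambda_i\ge\Lambda$. By \eqref{eq:vert},
$$\sum e_{s_i}\le\kappa(1+\Lambda)\le\kappa\sum(1+\lambda_i).$$
So $e_{s_i}\le\kappa(1+\lambda_i)$ for some $i$. Proposition \ref{prop:fib} applies to $v=v_i$ with $\lambda=1+\lambda_i$. It gives
$$c\big(A'(v)-1+\ex(v)\big)\le\ex(v)+(1+\delta)A'(v).$$
Hence $\delta A'(v)\le c$, which contradicts Step 1.

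\step{Step 4. The case $\Lambda>\Lambda_0$: the other valuations.}
Let $v=\ord_E$ be trivial on $k(t)$. For a general $s$, take a component of $E\cap\{t=s\}$. At its generic point choose regular parameters, the first of which defines $E$. Let $v_j$ be the monomial valuation with weights $(j,1)$. As $j\to\infty$, we have $v_j/j\to v$ on rational functions and on top forms, while $v_j(F_s)$ is positive and bounded. In the limit, Proposition \ref{prop:fib} gives $c\,v(\fa')/m'\le(1+\delta)A'(v)$. If $\ex(v)>0$, we again get $\delta A'(v)\le c$.
\end{proof}

\section{Proof of Theorems \ref{A} and \ref{B}}\label{sec:main}
\subsection{The Noether--Fano inequalities}
Let $V$ be a normal variety birational to $X$, and let $\fa=(g_1,g_2)$ be a pencil of degree $m$. Removing a closed set of codimension at least two, we get a smooth open $V^\circ\subset V$ on which the maps $V\dashrightarrow X$ and $g_1/g_2:V\dashrightarrow\PP^1$ are defined. Let $M$ be the class of a fibre of $g_1/g_2$. In the situation of Notation \ref{not:fib} we also require $t$ to be defined on $V^\circ$, and we write $F$ for the class of its fibre.

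\begin{lemma}\label{lem:NF}
There is a proper closed subset of $V^\circ$ such that the following hold for every complete irreducible curve $C\subset V^\circ$ not contained in it.
\begin{enumerate}
\item If $\mult_B\fa\le m/2$ for all linear sections $B$ of codimension two, then $(K_V+\frac2mM)\cdot C\ge0$.
\item In the situation of Notation \ref{not:fib} with $m'>0$, we have $(K_V+\frac1{m'}M)\cdot C\ge0$. The inequality is strict if $F\cdot C>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $E$ run over the prime divisors of $V^\circ$, with valuations $v_E$. Then
$$K_V\sim-2H+\sum(A(v_E)-1)E,\qquad M\sim mH-\sum v_E(\fa)E .$$
So (1) follows from Corollary \ref{cor:can}. In (2) we also have $F\sim H-\sum v_E(I_B)E$, and therefore
$$K_V+\tfrac1{m'}M\sim_\Q\Lambda F-\sum\ex(v_E)E .$$
By Theorem \ref{thm:fib}, $\sum\ex(v_E)E\le\sum_s\lambda_sF_s$ for some $\lambda_s\ge0$, almost all zero, with $\sum\lambda_s<\Lambda$. Since $F\cdot C\ge0$, (2) follows.
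\end{proof}

\subsection{Proof of Theorem \ref{B}(1)}
We identify $k(V)$ with $k(X)$. The subfield $k(S)$ is algebraically closed in it.

\step{Step 1. Every non-constant $f\in k(S)$ lies in $k(t)$, for some ratio $t$ of linear forms.}
Write $f=g_1/g_2$ with coprime forms. Cutting a general fibre of $V\to S$ by general ample divisors and taking a component, we get a curve $C$ as in Lemma \ref{lem:NF} with $M\cdot C=0$ and $K_V\cdot C<0$. So neither case of the lemma can occur. Thus we are in the situation of Notation \ref{not:fib} with $m'=0$, and $f\in k(t)$. Note that $t\in k(S)$, since $t$ is algebraic over $k(f)$.

\step{Step 2. We have $\dim S=1$.}
Otherwise, by Step 1, $k(S)$ contains algebraically independent ratios of linear forms $t_1,t_2$. Also, $t_2-t_1^2\in k(t_3)$ for a third such ratio. So $t_2-t_1^2$ is constant on a general fibre of $t_3$. After clearing denominators, this is a cubic equation on an integral hypersurface of degree $n>3$ in a hyperplane. Hence it holds on the whole hyperplane. There, $t_1^2$ can be a ratio of linear forms only if $t_1$ is constant. So $t_1$ and $t_2$ are constant on the general fibre of $t_3$, a contradiction.

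Thus $k(S)$ is algebraic over $k(t)$. The fibres of $X'\to\PP^1$ are integral, so $k(S)=k(t)$. \qed

\subsection{Proof of Theorem \ref{A}}
If $X$ is birational to $S\times\PP^1$, we may take $S$ to be smooth and affine. Then $S\times\PP^1\to S$ is a Fano fibration with $\dim S=n-1>1$. This contradicts Theorem \ref{B}(1). \qed

\subsection{Proof of Theorem \ref{B}(2)}
Choose an integer $\mu\ge1$ such that $\cM=|-\mu K_V|$ is very ample. Let $Y$ be a normal projective model of $V$, and let $\cM_Y$ be the transform of $\cM$. Since $V$ is terminal,
\begin{equation}\label{eq:term}
K_Y+\tfrac1\mu\cM_Y\sim_\Q\sum a_EE,\qquad a_E>0,
\end{equation}
where $E$ runs over the divisors of $Y$ that are exceptional over $V$. Let $m$ be the degree of $\cM_X$. Taking $Y=X$, we get $m\ge2\mu$.

Let $\fa$ be a general pencil in $\cM_X$, so that $M=-\mu K_V$. Let $C\subset V^\circ$ be a general complete intersection curve of very ample divisors. Then $K_V\cdot C<0$.

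\step{Step 1. Case (1) of Lemma \ref{lem:NF} holds.}
Otherwise we are in the situation of Notation \ref{not:fib}, with $b>m/2\ge1$. The system $\cM_X$ embeds a dense open subset of $X$. So by Bertini's theorem, $\fa$ has multiplicity one along each component of its zero set that is not in the base locus of $\cM_X$. Hence $B$ is one of the finitely many components of this base locus, and $b=\mult_B\cM_X$.

Take $Y=X'$ in \eqref{eq:term} and restrict to a general fibre. This gives $m'\ge\mu$. Since $F\cdot C>0$, Lemma \ref{lem:NF}(2) gives $(1-\mu/m')K_V\cdot C>0$. This is impossible.

\step{Step 2. End of the proof.}
Lemma \ref{lem:NF}(1) gives $m\le2\mu$, so $m=2\mu$. By \eqref{eq:term}, $\chi$ contracts no divisor. So it is an open embedding on an open set $U\subset X$ whose complement has codimension at least two. The set $U$ contains complete curves, and every prime divisor of $V$ is ample. Hence every prime divisor of $V$ meets $\chi(U)$. Thus $\chi$ is an isomorphism in codimension one. It identifies the anticanonical rings of $X$ and $V$, and is therefore an isomorphism. \qed

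\end{document}
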